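\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\title{The $h$-principle for Levi indefinite CR structures in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
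We prove that CR structures of signature $(1,1)$ satisfy the $h$-principle on closed five-manifolds.
On any closed cooriented contact five-manifold,
every compatible almost CR structure of this signature is a uniform limit of integrable ones,
and the inclusion of the space of integrable structures is a weak homotopy equivalence.
Consequently, a closed orientable five-manifold is a real hypersurface of signature $(1,1)$ in some complex threefold
if and only if its tangent bundle is the sum of a trivial real line bundle and two complex line bundles.
In particular, every closed oriented five-manifold is dominated by a Levi non-degenerate CR manifold.
The proof cancels the Nijenhuis tensor by the quadratic interaction of rapidly oscillating theta functions.
\end{abstract}

\maketitle

\section{Introduction}

A closed strictly pseudoconvex CR manifold of dimension $2n+1 \geq 5$ bounds a complex manifold,
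and its topology is constrained as a result.
By theorems of Bungart~\cite{Bun} and Popescu-Pampu~\cite{PP},
a product of real cohomology classes of degree at most $n-1$ vanishes once its total degree reaches $n+2$.
Takeuchi~\cite{Tak20} obtained the same bound for Chern monomials
and asked whether it survives when the Levi form is only non-degenerate.
He recently showed, using circle bundles over pseudo-K\"ahler manifolds,
that both bounds fail for $n=4$ and $n \geq 6$~\cite{Tak26}.
He also observed that his construction cannot give a counterexample for Chern monomials when $n=2$.

Behind these results lies a more basic question:
which closed manifolds admit a non-degenerate CR structure with indefinite Levi form?
In this paper, we answer it completely in dimension five,
the first dimension in which integrability is a non-trivial condition.
It turns out that integrability imposes no restriction at all,
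either on the manifold or on its contact structure.

Let $\theta$ be a contact form on a five-manifold $M$, and set $H = \ker\theta$.
A \emph{compatible almost CR structure} is a complex structure $J$ on $H$ that preserves $d\theta|_H$.
Its eigenbundle $T^{1,0}M$ carries the non-degenerate Levi form $-\ii\, d\theta(Z,\overline{W})$,
and $J$ is \emph{integrable}, or a \emph{CR structure}, if the sections of $T^{1,0}M$ are closed under the Lie bracket.
Denote by $\calA$ the space of smooth compatible almost CR structures of signature $(1,1)$,
and by $\calI \subset \calA$ the subspace of integrable ones.
Both spaces carry the $C^\infty$ topology.

\begin{theorem}
\label{thm:main}
Let $M$ be a closed five-manifold with a contact form $\theta$.
\begin{enumerate}
\item Every element of $\calA$ is a uniform limit of elements of $\calI$.
If $M$ and $\theta$ are real-analytic, the approximating CR structures can be chosen real-analytic.
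\item The inclusion $\calI \hookrightarrow \calA$ is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

The contact structure is arbitrary here, and it is not changed by the approximation.
Combining Theorem~\ref{thm:main} with the existence theorem for contact structures~\cite{CPP,BEM},
we obtain the following characterization.

\begin{corollary}
\label{cor:existence}
A closed orientable five-manifold $M$ admits a Levi non-degenerate CR structure of signature $(1,1)$ if and only if
\[
TM \cong \bbR \oplus \xi_+ \oplus \xi_-
\]
for some complex line bundles $\xi_+$ and $\xi_-$.
For any such splitting, $M$ can be realized as a real-analytic hypersurface of signature $(1,1)$
in an open complex threefold, with $T^{1,0}M \cong \xi_+ \oplus \xi_-$.
\end{corollary}

For example, the corollary applies to every closed parallelizable five-manifold.
The torus $T^5$ then violates the cup-product bound,
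while $S^1 \times \bbC P^1 \times \bbC P^1$ has a CR structure with $c_1^2 \neq 0$ and $c_2 \neq 0$.
In fact, no vanishing theorem for cup products can hold beyond those valid on all five-manifolds.

\begin{corollary}
\label{cor:domination}
For every closed connected oriented five-manifold $X$,
there exist a closed connected CR five-manifold $M$ of signature $(1,1)$ and a map $M \to X$ of non-zero degree.
In particular, $H^*(X;\bbR)$ is a subring of $H^*(M;\bbR)$.
\end{corollary}

The closed examples of signature $(1,1)$ that we know of in the literature come from special constructions,
such as circle bundles and the twistor CR manifolds of LeBrun~\cite{LeB}.
Jacobowitz and Landweber~\cite{JL} proved a general existence theorem for CR structures,
but on open manifolds, under homological assumptions, and without control of the Levi form.
The analyticity in Theorem~\ref{thm:main} is needed for the realization as a hypersurface,
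because smooth CR structures of signature $(1,1)$ need not be locally embeddable~\cite{JT}.

Our proof rests on two features of this signature.
First, the linearized integrability equation is solvable up to a finite-dimensional obstruction.
Second, its homogeneous version has solutions of both positive and negative frequency along the Reeb field.
The product of two such solutions has a non-oscillating part,
and we show that this part can be prescribed so as to cancel any Nijenhuis tensor.
Cancelling an error by the mean of a quadratic term is the idea of convex integration,
due to Nash~\cite{Nas} and Gromov~\cite{Gro};
our theta functions play the role of the Beltrami flows of De Lellis and Sz\'ekelyhidi~\cite{DS}.
Only one oscillatory step is needed, and it is followed by a fixed point argument.
In that argument the amplitudes absorb the low-frequency part of the equation,
much as the gluing parameters do in the work of Taubes~\cite{Tau} on anti-self-dual metrics.

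Section~\ref{sec:equation} sets up the integrability equation, its linear theory, and a regularity lemma.
Section~\ref{sec:blocks} constructs the oscillating building blocks.
The first part of Theorem~\ref{thm:main} is proved in Section~\ref{sec:approximation}.
Section~\ref{sec:families} contains the proofs of the second part and of the corollaries,
and shows that $1/2$ is the critical H\"older exponent for the approximation.

\section{Almost CR structures on contact five-manifolds}
\label{sec:equation}

Fix $(M,\theta)$ as in Theorem~\ref{thm:main} and $J \in \calA$, and let $T$ be the Reeb field.
All vector bundles are given Hermitian metrics and unitary connections.
We write $\nabla$ for the covariant derivative in the directions of $H$ only.
In the \emph{analytic case}, $M$, $\theta$, and $J$ are real-analytic,
and we choose the metrics and connections real-analytic, as we may by~\cite{Gra}.

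\subsection{The integrability equation}

We use the standard description of deformations with fixed contact structure; compare~\cite{AGL}.
Take a local frame $Z_1,Z_2$ of $T^{1,0}M$ in which the Levi form is $\diag(1,-1)$, and set
\[
L_1 = \overline{Z}_1, \qquad L_2 = \overline{Z}_2, \qquad K_1 = Z_1, \qquad K_2 = -Z_2.
\]
We call this an \emph{adapted frame}. Modulo $H \otimes \bbC$, it satisfies
\begin{equation}
\label{eq:brackets}
[L_a,K_b] \equiv \ii\,\delta_{ab} T, \qquad [L_1,L_2] \equiv [K_1,K_2] \equiv 0.
\end{equation}
For $\mu \in \Hom(T^{0,1}M,T^{1,0}M)$, write $\mu L_a = \sum_b \mu_{ab}K_b$.
The form $d\theta$ vanishes on the graph of $\mu$ exactly when $\mu_{12}=\mu_{21}$.
Let $E$ be the rank three bundle of such $\mu$.
The elements of $\calA$ uniformly close to $J$ are the structures $J_\mu$
whose $(0,1)$-bundle is the graph of a uniformly small smooth section $\mu$ of $E$.

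Set $F = \Hom(\bigwedge^2 T^{0,1}M, T^{1,0}M)$.
The bracket of two sections of the graph lies in $H \otimes \bbC$.
Hence $J_\mu$ is integrable if and only if the section $N(\mu)$ of $F$ defined by
\[
N(\mu)(L,L') = (\pi^{1,0} - \mu\pi^{0,1})[L+\mu L, L'+\mu L']
\]
vanishes, where $\pi^{1,0}$ and $\pi^{0,1}$ are the projections determined by $J$.
The coefficient of $K_c$ in $N(\mu)(L_1,L_2)$ is
\begin{equation}
\label{eq:components}
L_1\mu_{2c} - L_2\mu_{1c} + \sum_b (\mu_{1b}K_b\mu_{2c} - \mu_{2b}K_b\mu_{1c})
\end{equation}
plus a polynomial of degree at most three in the $\mu_{ab}$. Thus
\begin{equation}
\label{eq:expansion}
N(\mu) = N_0 + D\mu + Q(\mu \otimes \nabla\mu) + r(\mu).
\end{equation}
Here $N_0$ is the Nijenhuis tensor of $J$, and $D$ is the linearization of $N$ at $0$.
The bundle map $Q \colon H^* \otimes E \otimes E \to F$ is given by
\[
Q(\mu \otimes \nabla\nu)(L,L') = (\nabla_{\mu L}\nu)L' - (\nabla_{\mu L'}\nu)L,
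\]
where the factor $H^*$ is always understood to be moved to the front.
The term $r$ is a fiberwise polynomial with only quadratic and cubic terms.
Note that $\overline{\mu}$ does not occur in \eqref{eq:expansion}.

\subsection{The linearized equation}

Fix an exponent $24 < p < \infty$.
For $k=0,1,2$, let $W^k$ be the Folland--Stein space of sections $u$ with $\nabla^j u \in L^p$ for $j \leq k$.
Let $W^{-1}$ be the dual of the space $W^1$ formed with the conjugate exponent;
its elements are the sums $g_0 + \nabla^* g_1$ with $g_0,g_1 \in L^p$.
We denote the norm of $W^k$ by $\norm{\cdot}_k$, the supremum norm by $\norm{\cdot}_\infty$,
and the H\"older seminorm for the Carnot--Carath\'eodory distance by $|\cdot|_\alpha$.

The Sobolev inequality $|u|_{1-6/p} \leq C\norm{u}_1$ of \cite{FS,Fol} shows that $W^1 \subset C^0$ is compact.
Compare $u$ with its averages over balls of radius $h$, whose volume is comparable to $h^6$. This gives
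\begin{equation}
\label{eq:Morrey}
\norm{u}_\infty + h^\alpha |u|_\alpha \leq C h^{-6/p}(\norm{u}_0 + h\norm{u}_1)
\end{equation}
for $0<h\leq 1$ and $0<\alpha \leq 1-6/p$.

\begin{lemma}
\label{lem:linear}
The kernel of the formal adjoint $D^*$ is a finite-dimensional space of smooth sections.
Let $B$ be a non-negative self-adjoint smoothing operator on $F$ with $\ker B \cap \ker D^* = 0$.
Then $DD^*+B \colon W^{k+2} \to W^k$ is an isomorphism for $k=-1,0$.
\end{lemma}

\begin{proof}
We use two standard facts about the Heisenberg calculus~\cite{BG}.
First, let a formally self-adjoint operator of order two satisfy the Rockland condition:
its model operator at each point is injective on the smooth vectors
of every non-trivial irreducible unitary representation of the Heisenberg group.
Then it has a two-sided parametrix of order $-2$; see \cite{Pon} or \cite[Theorem~A]{DH}.
Second, operators of order zero are bounded on $L^p$ for $1<p<\infty$,
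being $L^2$-bounded singular integrals for the Carnot--Carath\'eodory distance~\cite{FS,NS}.

In the model algebra, the relations \eqref{eq:brackets} are equalities.
Consider a representation as above, in which $T$ acts as $\ii\lambda$.
Since $L_1^* = -K_1$ and $L_2^* = K_2$, we have
\[
[L_1,L_1^*] = \lambda, \qquad [L_2,L_2^*] = -\lambda.
\]
Hence $L_1^*$ is injective if $\lambda>0$, and $L_2^*$ is injective if $\lambda<0$.
If $\lambda=0$, they are scalars, not both zero.
By \eqref{eq:components}, the model of $D^*$ is, up to isomorphisms of the fibers,
\[
(\phi_1,\phi_2) \longmapsto (L_2^*\phi_1,\; L_1^*\phi_1 - L_2^*\phi_2,\; L_1^*\phi_2).
\]
This map is injective as soon as one of $L_1^*$ and $L_2^*$ is.
Thus $DD^*$ satisfies the Rockland condition.

Its parametrix maps $W^k$ to $W^{k+2}$ for $k=-1,0$.
Therefore $\ker D^*$ is as stated, and $DD^*+B$ is Fredholm.
Both its kernel and its cokernel are represented by smooth solutions of $(DD^*+B)\phi=0$.
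Such a solution satisfies $D^*\phi=0$ and $B\phi=0$, and so it vanishes.
\end{proof}

One may always take for $B$ the orthogonal projection onto $\ker D^*$. Define
\[
R = D^*(DD^*+B)^{-1}, \qquad \Pi = B(DD^*+B)^{-1}.
\]
Then $\Pi$ maps $W^{-1}$ continuously to $C^\infty$, and
\begin{equation}
\label{eq:R}
DR = 1-\Pi, \qquad \norm{Rg}_1 \leq C\norm{g}_0, \qquad \norm{Rg}_0 \leq C\norm{g}_{-1}.
\end{equation}

We call $J \in \calI$ \emph{unobstructed} if $\ker D^*=0$, or equivalently, if $D \colon W^1 \to W^0$ is surjective.
If $N(\mu)=0$, then the operator $D$ of $J_\mu$ agrees with the derivative $N'(\mu)$ up to bundle isomorphisms.
Hence $J_\mu$ is unobstructed exactly when $N'(\mu) \colon W^1 \to W^0$ is surjective.

\subsection{Regularity}

The equation $N(\mu)=0$ is underdetermined, so regularity requires a condition on the form of the solution.
The proof below is an instance of the parameter trick of Angenent~\cite{Ang}.

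\begin{lemma}
\label{lem:regularity}
There exists $\delta>0$, locally uniform in $J$, with the following property.
Suppose that
\[
\mu = m + D^*\phi, \qquad m \in C^\infty, \quad \phi \in W^2, \quad \norm{\mu}_\infty \leq \delta, \quad N(\mu)=0.
\]
Then $\mu$ is smooth.
In the analytic case, $\mu$ is real-analytic if $m$ is.
If $J$ and $m$ depend continuously on a parameter in $C^\infty$, and $\phi$ does so in $W^2$, then $\mu$ does so in $C^\infty$.
\end{lemma}

\begin{proof}
Choose contact vector fields $V_1,\dots,V_l$ that span $TM$ at every point.
For $t \in \bbR^l$, let $U_t$ be the pullback of sections by the time-one flow of $\sum t_jV_j$,
defined by parallel transport along the flow lines.
Since the flow preserves $H$, the operators $U_t$ act on $W^k$ and are strongly continuous in $t$.
For the same reason,
\[
\Psi(t,\psi) = U_t N(m + D^*U_t^{-1}\psi)
\]
is a polynomial in $\psi$, $\nabla\psi$, and $\nabla^2\psi$,
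affine in $\nabla^2\psi$, whose coefficients are smooth on $\bbR^l \times M$.
Thus $\Psi \colon \bbR^l \times W^2 \to W^0$ is smooth, and $\Psi(t,U_t\phi)=0$.

The $\psi$-derivative of $\Psi$ at $(0,\phi)$ is
\[
\chi \longmapsto DD^*\chi + Q(\mu \otimes \nabla D^*\chi) + Q(D^*\chi \otimes \nabla\mu) + r'(\mu)D^*\chi.
\]
The second term has norm $O(\delta)$, and the last two are compact because $W^1 \subset C^0$ is compact.
For small $\delta$, this operator is therefore Fredholm.
Choose finitely many smooth sections $\chi_j$ such that the functionals $\langle \cdot,\chi_j\rangle$ separate its kernel, and set
\[
\widetilde\Psi(t,\psi) = \bigl(\Psi(t,\psi),\ (\langle \psi,\chi_j\rangle - \langle \phi,U_t^*\chi_j\rangle)_j\bigr).
\]
This map is smooth and vanishes at $(t,U_t\phi)$.
Its $\psi$-derivative at $(0,\phi)$ is injective and Fredholm, and so has a bounded left inverse $G$.
The implicit function theorem for $G\widetilde\Psi$, with its uniqueness statement,
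shows that the continuous map $t \mapsto U_t\phi \in W^2$ is smooth near $0$.
Since $W^2 \subset C^0$ and the $V_j$ span $TM$, evaluation at points shows that $\phi$ is smooth.

In the analytic case, take $V_j$ and $\chi_j$ real-analytic.
Then $\widetilde\Psi$ is a real-analytic map of Banach spaces near $(0,\phi)$,
and hence $t \mapsto U_t\phi$ and $\phi$ are real-analytic.
Finally, in the presence of a parameter, all $t$-derivatives of the implicit function depend continuously on it.
Their values at $t=0$ are the symmetrized derivatives of $\phi$ along the $V_j$, which control every $C^k$ norm.
\end{proof}

\section{Oscillating building blocks}
\label{sec:blocks}

For a diagonal matrix $\mu = \diag(v,u)$, the two components of \eqref{eq:components} are
\begin{equation}
\label{eq:diagonal}
(-L_2v,\ L_1u) + (-uK_2v,\ vK_1u).
\end{equation}
We look for $u$ and $v$ such that the first pair vanishes and the second has a prescribed mean.

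\subsection{Theta functions on a nilmanifold}

On $\bbR^2 \times \bbR^2 \times \bbR$ with coordinates $y=(y',y'',t)$,
consider the contact form $dt - y' \cdot dy''$ and the vector fields
\[
X_j = \frac{\partial}{\partial y'_j}, \qquad
X_{j+2} = \frac{\partial}{\partial y''_j} + y'_j\frac{\partial}{\partial t} \quad (j=1,2), \qquad
T = \frac{\partial}{\partial t}.
\]
They satisfy $[X_j,X_{k+2}] = \delta_{jk}T$.
They are invariant under the maps
\[
(y',y'',t) \longmapsto (y'+m,\ y''+m',\ t+m\cdot y''+l), \qquad m,m' \in \bbZ^2,\ l \in \bbZ,
\]
and so descend to divergence-free fields on the quotient $Y$, a closed nilmanifold of volume one.
An adapted frame is called \emph{constant} if its members are constant linear combinations of $X_1,\dots,X_4$.
For such a frame, the relations \eqref{eq:brackets} are equalities.

\begin{lemma}
\label{lem:theta}
Fix $\lambda \in 2\pi\bbZ_{>0}$ and a standard basis vector $\mathbf{e}$ of $\bbC^2$.
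For every constant adapted frame, there exist $u,v \in C^\infty(Y)$, depending smoothly on the frame, such that
\begin{gather*}
Tu = \ii\lambda u, \qquad Tv = -\ii\lambda v, \qquad L_1u = L_2v = 0, \\
\int_Y (-uK_2v,\ vK_1u) = \mathbf{e}.
\end{gather*}
\end{lemma}

\begin{proof}
The fields $L_1$ and $K_2$ commute, and $Z = aL_1+bK_2$ satisfies
\[
[Z,\overline Z] = \ii(|a|^2+|b|^2)T.
\]
In particular, no non-zero such $Z$ lies in the span of $X_3$ and $X_4$.
The span of $L_1$ and $K_2$ therefore has a basis $X_j - \sum_k \Omega_{jk}X_{k+2}$, $j=1,2$.
The two bracket relations say that $\Omega$ is symmetric and that $\operatorname{Im}\Omega$ is positive definite.
Hence the series
\[
\sum_{m \in \bbZ^2} \exp\Bigl(\ii\lambda\bigl(t + m\cdot y'' + \tfrac12 (y'+m)\cdot\Omega(y'+m)\bigr)\Bigr)
\]
defines a smooth function on $Y$ that depends smoothly on $\Omega$.
It is non-zero, being a Fourier series in $y''$ with non-zero coefficients,
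and each term is annihilated by the above basis.
Let $\sigma$ be this function divided by its $L^2$ norm. Then
\[
T\sigma = \ii\lambda\sigma, \qquad L_1\sigma = K_2\sigma = 0, \qquad K_1\overline\sigma = L_2\overline\sigma = 0,
\]
and \eqref{eq:brackets} gives $K_2L_2\sigma = \lambda\sigma$ and $K_1L_1\overline\sigma = -\lambda\overline\sigma$.
Take
\[
(u,v) = (\lambda^{-1}L_2\sigma,\ \overline\sigma) \qquad\text{or}\qquad (u,v) = (\sigma,\ \lambda^{-1}L_1\overline\sigma).
\]
Since $L_1$, $L_2$, and $T$ commute, the differential equations hold in both cases.
Integration by parts turns the required integral into $\int_Y (vK_2u,\ -uK_1v)$.
This equals $(1,0)$ in the first case and $(0,1)$ in the second.
\end{proof}

\subsection{Transplanting the blocks}

We now place rescaled copies of these functions on $M$.

\begin{proposition}
\label{prop:waves}
There exist continuous complex affine maps
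\[
w_h \colon C^2(M,F) \longrightarrow C^2(M,E), \qquad 0<h\leq 1,
\]
which preserve smoothness and have the following property.
For every $A>0$ there is a constant $C$, independent of $h$, such that, if $\norm{a}_{C^2} \leq A$, then
$w = w_h(a)$ and $e = Q(w \otimes \nabla w) - a$ satisfy
\begin{gather}
\label{eq:wave-size}
\norm{w}_\infty + h\norm{\nabla w}_\infty + \norm{Dw}_\infty \leq Ch^{1/2}, \\
\label{eq:wave-error}
\norm{e}_0 + h^{-1}\norm{e}_{-1} \leq C.
\end{gather}
\end{proposition}

\begin{proof}
Cover $M$ by finitely many contractible Darboux charts, in which $\theta = dt - y'\cdot dy''$,
and choose an adapted frame on each of them.
In every chart, the Reeb field of $M$ is $\partial/\partial t$.
List each chart twice, once for each standard basis vector of $\bbC^2$.
This gives charts $O_j$ and local sections $\mathbf{e}_j$ of $F$.
A partition of unity provides sections $\ell_j \in C_c^\infty(O_j,F^*)$
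with $a = \sum_j \ell_j(a)\mathbf{e}_j$ for all $a$.
Choose $\chi_j \in C_c^\infty(O_j)$ equal to one on the support of $\ell_j$,
and choose \emph{distinct} numbers $\lambda_j \in 2\pi\bbZ_{>0}$.

Express the adapted frame on $O_j$ in terms of $X_1,\dots,X_4$ and freeze the coefficients at $x \in O_j$.
Lemma~\ref{lem:theta}, applied to the resulting constant frame with $\lambda_j$ and $\mathbf{e}_j$,
gives smooth functions $u_j(x,y)$ and $v_j(x,y)$ on $O_j \times Y$.
For any function $\Phi$ on $O_j \times Y$, write
\[
\Phi^h(x) = \Phi(x,\delta_h x), \qquad \delta_h(y',y'',t) = (y'/h,\ y''/h,\ t/h^2).
\]
With superscripts indicating the variable of differentiation, we have
\begin{equation}
\label{eq:chain}
X_i\Phi^h = h^{-1}(X_i^y\Phi)^h + (X_i^x\Phi)^h, \qquad
T\Phi^h = h^{-2}(T^y\Phi)^h + (T^x\Phi)^h.
\end{equation}
Define
\[
w_h(a) = h^{1/2}\sum_j (G_j^+ + G_j^-), \qquad
G_j^+ = \diag(0,\ \ell_j(a)u_j^h), \quad G_j^- = \diag(\chi_jv_j^h,\ 0),
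\]
where the matrices refer to the frame on $O_j$.
The bounds for $w$ and $\nabla w$ follow from \eqref{eq:chain}.
By \eqref{eq:diagonal} and Lemma~\ref{lem:theta}, the term of order $h^{-1}$ in $DG_j^\pm$ vanishes.
This proves \eqref{eq:wave-size}.

Next, write $\nabla G_j^\pm = h^{-1}\dot G_j^\pm + O(1)$,
where $\dot G_j^\pm$ is obtained by differentiating only in the variable $y$.
Up to a uniform error $O(h)$, the section $Q(w\otimes\nabla w)$ is the sum of all the products
$\Xi = Q(G_j^\pm \otimes \dot G_k^\pm)$, with independent signs.
Each product has compact support in $O_j \cap O_k$.
Its components in the chart $O_j$ satisfy
\[
\Xi = O(1), \qquad X_i\Xi = O(h^{-1}), \qquad T\Xi = \ii\kappa h^{-2}\Xi + O(1),
\]
where $\kappa = \pm\lambda_j \pm \lambda_k$.
Since $T\Xi = X_1(X_3\Xi) - X_3(X_1\Xi)$, we have $\norm{T\Xi}_{-1} = O(h^{-1})$.
Hence $\norm{\Xi}_{-1} = O(h)$ whenever $\kappa \neq 0$.

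If $\kappa=0$, then $j=k$ and the signs are opposite.
By \eqref{eq:diagonal}, the two such products with index $j$ add up to $\ell_j(a)\Phi_j^h$, where
\[
\Phi_j(x,\cdot) = (-u_jK_2v_j,\ v_jK_1u_j)
\]
is computed on $Y$ with the frame frozen at $x$.
The function $\Phi_j(x,\cdot) - \mathbf{e}_j$ has mean zero.
Applying the Green operator of the elliptic operator $\sum X_i^2 + T^2$ on $Y$ and using $T=[X_1,X_3]$, we obtain
\[
\Phi_j - \mathbf{e}_j = \sum_{i=1}^4 X_i^y\Psi_{ji}
\]
with $\Psi_{ji}$ smooth on $O_j \times Y$.
By \eqref{eq:chain}, $\Phi_j^h - \mathbf{e}_j = h\sum_i X_i\Psi_{ji}^h + O(h)$ on the support of $\ell_j$.
Therefore $\norm{\ell_j(a)(\Phi_j^h - \mathbf{e}_j)}_{-1} = O(h)$.
Summing over $j$ gives $\norm{e}_{-1} = O(h)$, and $e$ is uniformly bounded by \eqref{eq:wave-size}.
\end{proof}

\begin{remark}
\label{rem:copies}
Repeat the construction $k$ times, with all frequencies distinct, to obtain maps $w_h^{(1)},\dots,w_h^{(k)}$.
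All products between different copies have $\kappa \neq 0$.
Hence $w_{h,\gamma} = \sum_i \gamma_i w_h^{(i)}$ satisfies Proposition~\ref{prop:waves},
uniformly for unit vectors $\gamma \in \bbR^k$.
This freedom will be used only in Section~\ref{sec:families}.
\end{remark}

\section{Approximation by integrable structures}
\label{sec:approximation}

The section $w_h(-N_0)$ is an approximate solution of $N(\mu)=0$ in a weak norm.
We correct it by two terms, which treat the small part and the oscillating part of the error separately.
The following form of the contraction principle allows us to estimate only the sizes of these errors.

\begin{lemma}
\label{lem:contraction}
Let $\Theta$ be a holomorphic map from the open unit ball of a complex Banach space
into its closed ball of radius $1/4$.
Then $\Theta$ has a unique fixed point, and $1-\Theta'$ is invertible there.
In a continuous family of such maps, the fixed point varies continuously.
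\end{lemma}

\begin{proof}
Cauchy's estimate gives $\norm{\Theta'} \leq 1/3$ on the closed ball of radius $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(1)]
\emph{Step 1: the fixed point equation.}
Let $\Delta$ be the elliptic connection Laplacian on $E$. For $\tau>0$, set
\[
R_0 = (1-e^{-\tau\Delta})R, \qquad \Pi_0 = 1 - DR_0 = \Pi + De^{-\tau\Delta}R.
\]
Then $R_0 \colon W^0 \to W^1$ and $\Pi_0 \colon W^0 \to C^\infty$ are continuous.
Let $\eta$ be the norm of $R_0 \colon W^0 \to C^0$.
Since $R \colon W^0 \to C^0$ is compact and $e^{-\tau\Delta} \to 1$ strongly on $C^0$, we have $\eta \to 0$ as $\tau \to 0$.

We will choose a number $\Lambda \geq 1$, then $\tau$, and finally $h$.
Constants denoted by $C$ or $C_1$ are independent of all three.
The constants implicit in $O(\cdot)$ may depend on $\Lambda$ and $\tau$, but not on $h$.
Put
\[
\rho = h^{1/4}, \qquad [g] = h^{1/2}\norm{g}_0 + h^{-1/2}\norm{g}_{-1}.
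\]
Give the space of pairs $(f,g)$ of $L^p$ sections of $F$ the complete norm whose unit ball is
\begin{equation}
\label{eq:ball}
\norm{f}_0 \leq \Lambda\rho, \qquad [g] \leq \rho.
\end{equation}
For $(f,g)$ in this ball, define
\begin{gather*}
a = \Pi_0f + \Pi g - N_0, \qquad w = w_h(a), \qquad e = Q(w\otimes\nabla w) - a, \\
\nu_0 = R_0f, \qquad \nu_1 = Rg, \qquad z = w+\nu_1, \qquad \mu = z+\nu_0.
\end{gather*}
Then $N_0 + D\nu_0 + D\nu_1 = f+g-a$. The Leibniz rule gives
\[
\mu\otimes\nabla\mu = w\otimes\nabla w + \nu_1\otimes\nabla w + z\otimes\nabla\nu_1
+ \mu\otimes\nabla\nu_0 - \nabla\nu_0\otimes z + \nabla(\nu_0\otimes z).
\]
Substituting in \eqref{eq:expansion}, we obtain
\begin{equation}
\label{eq:splitting}
N(\mu) = (f-\hat f) + (g-\hat g),
\end{equation}
where
\begin{align*}
-\hat f &= Q(\nu_1\otimes\nabla w + z\otimes\nabla\nu_1) + Q(\mu\otimes\nabla\nu_0 - \nabla\nu_0\otimes z) + Dw + r(\mu), \\
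-\hat g &= e + Q(\nabla(\nu_0\otimes z)).
\end{align*}
The map $\Theta(f,g) = (\hat f,\hat g)$ is a continuous complex polynomial map,
and any fixed point of it gives a solution of $N(\mu)=0$.

\emph{Step 2: estimates.}
On the ball \eqref{eq:ball}, we have $\norm{a+N_0}_{C^2} = O(\rho)$.
For small $h$, Proposition~\ref{prop:waves} therefore applies with $A = \norm{N_0}_{C^2}+1$,
which does not depend on $\Lambda$ or $\tau$.
The definition of $\eta$ and \eqref{eq:R} give
\[
\norm{\nu_0}_\infty \leq \eta\Lambda\rho, \qquad \norm{\nu_0}_1 = O(\rho), \qquad
\norm{\nu_1}_0 + h\norm{\nu_1}_1 \leq Ch^{1/2}\rho.
\]
Since $p>24$, inequality \eqref{eq:Morrey} yields $\norm{\nu_1}_\infty \leq Ch^{1/2}$. Hence
\begin{equation}
\label{eq:z}
\norm{z}_\infty + h\norm{z}_1 \leq Ch^{1/2} = C\rho^2, \qquad \norm{\mu}_\infty = O(\rho).
\end{equation}
The $L^p$ norm of the first term of $\hat f$ is at most
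\[
C(\norm{\nu_1}_0\norm{\nabla w}_\infty + \norm{z}_\infty\norm{\nu_1}_1) \leq C\rho,
\]
and the other three terms are $O(\rho^2)$.
Next, $[e] = O(\rho^2)$ by \eqref{eq:wave-error}.
The operator $Q \circ \nabla$ is bounded from $W^1$ to $W^0$ and from $W^0$ to $W^{-1}$, so that
\begin{equation}
\label{eq:cross-term}
\begin{split}
[Q(\nabla(\nu_0\otimes z))]
&\leq Ch^{-1/2}\norm{\nu_0}_\infty(\norm{z}_0 + h\norm{z}_1) + Ch^{1/2}\norm{\nu_0}_1\norm{z}_\infty \\
&\leq C\eta\Lambda\rho\, h^{-1/2}(\norm{w}_0 + h\norm{w}_1) + O(\rho^2).
\end{split}
\end{equation}
Altogether, there is $C_1 \geq 1$ such that
\begin{equation}
\label{eq:final-estimate}
\norm{\hat f}_0 \leq C_1\rho + O(\rho^2), \qquad [\hat g] \leq C_1\eta\Lambda\rho + O(\rho^2).
\end{equation}
Take $\Lambda = 8C_1$, and then take $\tau$ so small that $\eta \leq \eta_0 = (8C_1\Lambda)^{-1}$.
For all sufficiently small $h$, the map $\Theta$ sends the unit ball into the ball of radius $1/4$.
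It has a fixed point by Lemma~\ref{lem:contraction}.

\emph{Step 3: conclusion.}
The resulting solution has the form
\[
\mu = (w - e^{-\tau\Delta}Rf) + D^*\phi, \qquad \phi = (DD^*+B)^{-1}(f+g) \in W^2.
\]
The term in parentheses is smooth because $a$ is smooth.
By Lemma~\ref{lem:regularity} and \eqref{eq:z}, we conclude that $J_\mu \in \calI$
and that $J_\mu \to J$ uniformly as $h \to 0$.

Suppose finally that $M$ and $\theta$ are real-analytic.
We may assume that $J$ is real-analytic:
approximate it by an analytic section of $\End H$,
and project fiberwise to the nearest compatible structure.
For fixed $h$, the sections $w_h(a)$ with $\norm{a}_{C^2}\leq A$ form a precompact subset of $C^1$.
We may therefore replace $w_h$ by $e^{-\tau'\Delta}w_h$,
with $\tau'>0$ so small that these sections change by at most $h^2$ in $C^1$.
This preserves \eqref{eq:wave-size} and \eqref{eq:wave-error}.
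The heat operator of an analytic Laplacian takes values in analytic sections~\cite{KN}.
Thus the term in parentheses is now real-analytic, and so is $\mu$ by Lemma~\ref{lem:regularity}.
\end{proof}

\section{Families and topological consequences}
\label{sec:families}

\subsection{The parametric theorem}

Let $\bbB$ be a closed Euclidean unit ball,
and let $(J_s)_{s\in\bbB}$ be a continuous family in $\calA$ with $J_s \in \calI$ for $s \in \partial\bbB$.
To prove Theorem~\ref{thm:main}~(2), we must deform it into $\calI$ through families of the same kind.

Since $\bbB$ is contractible, the $J_s$ are conjugate to one structure
by a continuous family of symplectic automorphisms of $H$.
We use these to transport adapted frames and to identify the bundles $E$ and $F$ for different $s$.
All objects constructed so far then depend continuously on $s$, and all estimates are uniform.
We usually omit $s$ from the notation.

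There is a finite-dimensional space $\calK$ of smooth sections of $F$
whose orthogonal projection $P$ satisfies $\ker P \cap \ker D_s^* = 0$ for all $s$.
Indeed, by Lemma~\ref{lem:linear} this condition is equivalent to the invertibility of $D_sD_s^*+P$.
It is thus open in $s$, and it persists when $\calK$ is enlarged, so compactness applies.

We first move the boundary values into the unobstructed locus.

\begin{proposition}
\label{prop:unobstructed}
The family $(J_s)_{s\in\partial\bbB}$ is homotopic in $\calI$ to a family of unobstructed structures.
\end{proposition}

\begin{proof}
Here $N_0=0$. Take $B=P$.
Then $\Pi$ has values in $\calK$, and its restriction to $\calK$ is positive definite.
Put $\Pi_1 = (\Pi|_\calK)^{-1}\Pi$, which is the identity on $\calK$.
Let $d$ be the real dimension of the space of complex affine maps $\calK \to \calK$,
and use Remark~\ref{rem:copies} with $k > d + \dim\bbB$.
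For $a \in \calK$ with $|a|\leq 1$ and a unit vector $\gamma \in \bbR^k$, set
\[
w = w_{h,\gamma}(a), \qquad \nu = RDw, \qquad \widetilde w = w-\nu.
\]
Then $D\widetilde w = \Pi Dw$ and $\norm{\nu}_\infty + \norm{\nu}_1 = O(h^{1/2})$.
Let $N_2$ be the quadratic part of $N$.
Using \eqref{eq:wave-error} and $\nu\otimes\nabla w = \nabla(\nu\otimes w) - \nabla\nu\otimes w$,
we find that $\norm{N_2(\widetilde w) - a}_{-1} = O(h)$.
Fix $h$ so small that
\begin{equation}
\label{eq:quadratic}
|\Pi_1N_2(\widetilde w) - a| \leq 1/8
\end{equation}
for all $s$, $\gamma$, and $a$.

We next choose $\gamma$ as a function of $(s,\varepsilon) \in \partial\bbB \times (0,1)$.
The affine map $a \mapsto \Pi Dw_{h,\gamma}(a)$ depends linearly on $\gamma$,
and so defines a linear map $\Gamma_s \colon \bbR^k \to \bbR^d$.
The non-surjective linear maps form a set of codimension $k-d+1 > \dim\bbB$.
By transversality, there is a continuous family of surjective maps $\Gamma_{s,\varepsilon}$
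with $\norm{\Gamma_{s,\varepsilon} - \Gamma_s} \leq \varepsilon^2$.
Their kernels form a vector bundle whose rank exceeds the dimension of its base.
Let $\gamma(s,\varepsilon)$ be a unit section of it. With this choice, $\Pi Dw = O(\varepsilon^2)$.

Now put $\mu = \varepsilon\widetilde w + \varepsilon^2Rf$ with $f \in W^0$. Then
\begin{equation}
\label{eq:two-brackets}
\varepsilon^{-2}N(\mu) = \bigl(f + \varepsilon^{-2}(N(\mu)-D\mu)\bigr) + \bigl(\varepsilon^{-1}\Pi Dw - \Pi f\bigr).
\end{equation}
The first bracket is $f + N_2(\widetilde w)$ plus $\varepsilon$ times a polynomial in $(f,a,\varepsilon)$ with bounded coefficients.
For small $\varepsilon$, the contraction principle gives a zero $f = -N_2(\widetilde w) + O(\varepsilon)$ of this bracket,
holomorphic in $a$.
Substitute it in the second bracket, which lies in $\calK$, and apply $(\Pi|_\calK)^{-1}$.
By \eqref{eq:quadratic}, the result is $a - \Theta(a)$ with $|\Theta| \leq 1/8 + O(\varepsilon)$.
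Lemma~\ref{lem:contraction} now gives a solution of $N(\mu)=0$,
continuous in $(s,\varepsilon)$ for small $\varepsilon>0$.

At this solution, the map sending $(f,a)$ to the pair of brackets in \eqref{eq:two-brackets} has invertible derivative.
Hence $N'(\mu)$ is surjective.
Moreover, $\mu = \varepsilon w + D^*\phi$,
where $\varepsilon w \to 0$ in $C^\infty$ and $\phi \to 0$ in $W^2$ as $\varepsilon \to 0$, uniformly in $s$.
By Lemma~\ref{lem:regularity}, the structures $(J_s)_\mu$ form a continuous family in $\calI$,
which extends by $J_s$ at $\varepsilon=0$.
They are unobstructed for $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(2)]
By Proposition~\ref{prop:unobstructed}, we may assume that $J_s$ is unobstructed for $s\in\partial\bbB$.
Then $B_s = (1-|s|)P$ satisfies the hypothesis of Lemma~\ref{lem:linear} for every $s \in \bbB$.
Run the construction of Section~\ref{sec:approximation} with $\Lambda$, $\tau$, and $h$ independent of $s$.
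By Lemmas~\ref{lem:contraction} and~\ref{lem:regularity},
it gives uniformly small solutions $\mu_s$ that are continuous in $C^\infty$.

For $s \in \partial\bbB$, we join $\mu_s$ to zero through solutions.
At these points $N_0=0$ and $\Pi=0$.
Introduce parameters $\varepsilon,\beta \in [0,1]$ in the construction by setting
\[
R_0 = (1-\beta e^{-\tau\Delta})R, \qquad a = \beta De^{-\tau\Delta}Rf, \qquad w = \varepsilon\, w_h(a/\varepsilon^2),
\]
where $w = \varepsilon w_h(0)$ if $\beta=0$.
Identity \eqref{eq:splitting} remains valid.
Let $\eta_\beta$ be the norm of $R_0 \colon W^0 \to C^0$,
and choose $\varepsilon_0 \in (0,1]$ with $\varepsilon_0\eta_\beta \leq \eta_0$ for all $\beta$ and $s$.
Move $(\varepsilon,\beta)$ along the polygonal path
\[
(1,1) \longrightarrow (\varepsilon_0,1) \longrightarrow (\varepsilon_0,0) \longrightarrow (0,0).
\]
Along it, $\varepsilon\eta_\beta \leq \eta_0$, and the argument of $w_h$ is $O(\rho)$ in $C^2$.
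The bounds \eqref{eq:wave-size} and \eqref{eq:wave-error} acquire factors $\varepsilon$ and $\varepsilon^2$, respectively.
By \eqref{eq:cross-term}, estimate \eqref{eq:final-estimate} holds with $\varepsilon\eta_\beta$ in place of $\eta$.
If $h$ was chosen small enough, we therefore obtain a continuous family of small smooth solutions along the whole path.
At its end, $w=0$ and the unique fixed point is $f=g=0$.

Attach a collar to $\bbB$, parametrized by this path, and extend $J_s$ constantly across it.
We have found a continuous family of solutions $\mu$ on the enlarged ball that vanishes on its boundary.
The structures $(J_s)_{t\mu}$, $0 \leq t \leq 1$, give a homotopy in $\calA$,
fixed on the boundary and ending in $\calI$.
This completes the proof.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:existence}]
If $M$ has a CR structure of signature $(1,1)$,
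diagonalizing the Levi form with respect to a Hermitian metric splits $T^{1,0}M$ into two line bundles.

Conversely, let $TM \cong \bbR\oplus\xi_+\oplus\xi_-$.
Hermitian metrics on $\xi_+$ and $\overline{\xi_-}$ define a symplectic form on their sum,
and hence an almost contact structure on $M$.
Every almost contact structure on a closed manifold is homotopic to a contact structure~\cite{BEM};
in dimension five this is also proved in~\cite{CPP}.
Thus there is a contact form $\theta$ with $(H,d\theta) \cong \xi_+ \oplus \overline{\xi_-}$ as symplectic bundles.
We may take $\theta$ real-analytic, by approximation~\cite{Gra}.
The complex structure of $\xi_+\oplus\xi_-$ defines an element of $\calA$.
Theorem~\ref{thm:main} gives a real-analytic CR structure uniformly close to it,
and uniformly close structures have isomorphic $(1,0)$-bundles.
Finally, every real-analytic CR manifold of hypersurface type is a real hypersurface in a complex manifold~\cite{AF}.
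\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domination}]
By Serre's finiteness theorem, framed bordism agrees rationally with homology.
Hence there is a map $M_0 \to X$ of non-zero degree from a closed connected stably parallelizable five-manifold.
Such a manifold is parallelizable if the sum $b_0+b_1+b_2$ of its mod $2$ Betti numbers is even~\cite{BK}.
Thus one of $M_0$ and $M_0 \mathbin{\#} (S^2\times S^3)$ is parallelizable.
Both map to $X$ with non-zero degree, and Corollary~\ref{cor:existence} applies with trivial $\xi_\pm$.
The last assertion follows from Poincar\'e duality.
\end{proof}

\subsection{The critical exponent and limitations}

Our building blocks have amplitude $h^{1/2}$ at scale $h$, and this exponent cannot be improved.
The same threshold arises in the definition of the Nijenhuis tensor of a rough almost complex structure~\cite{HT}.

\begin{proposition}
Give $\calA$ the topology of the norm $\norm{\cdot}_\infty + |\cdot|_\alpha$.
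Then $\calI$ is dense in $\calA$ if $0<\alpha<1/2$, and closed in $\calA$ if $1/2<\alpha\leq 1$.
\end{proposition}

\begin{proof}
If $\alpha<1/2$, choose $p>24$ with $\alpha + 6/p<1/2$.
For the solution $\mu = z+\nu_0$ of Section~\ref{sec:approximation},
estimates \eqref{eq:Morrey} and \eqref{eq:z} give $|z|_\alpha = O(h^{1/2-\alpha-6/p})$,
while $|\nu_0|_\alpha \leq C\norm{\nu_0}_1 = O(\rho)$.
This proves density.

Let $\alpha>1/2$.
Apply Young's inequality for Stieltjes integrals~\cite{You} along the flow lines of a field $X_i$ in a Darboux chart.
For every test function $\varphi$, it gives
\[
\Bigl|\int \varphi\, u\,X_iv\Bigr| \leq C_\varphi(\norm{u}_\infty + |u|_\alpha)\,|v|_\alpha.
\]
If $\mu_j \to 0$ in the given norm, it follows from \eqref{eq:expansion} that $N(\mu_j) \to N_0$ as distributions.
Hence $J$ is integrable if all the $J_{\mu_j}$ are.
\end{proof}

\begin{remark}
Both parts of Theorem~\ref{thm:main} fail for definite Levi forms.
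The torus $T^5$ has contact structures, and each of them has compatible almost CR structures of signature $(2,0)$.
None of these is integrable, by the cup-product theorem of \cite{Bun,PP}.
\end{remark}

\begin{remark}
We make no claim in dimensions seven and higher.
On the Heisenberg group, the tangential Cauchy--Riemann cohomology of positive and of negative frequency
is concentrated in the two degrees given by the signature.
Our construction needs both degrees to equal one, which happens only in signature $(1,1)$.
\end{remark}

\end{document}
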